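\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[final]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\norm}[1]{\left\Vert #1 \right\Vert}
\newcommand{\angles}[1]{\langle #1 \rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[The massive Yang-Mills equations]{Stable blow-up and the massless limit for the massive Yang-Mills equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a mass term destroys the global regularity of Yang-Mills fields on $\R^{1+3}$. For every compact gauge group with non-abelian Lie algebra, the smooth data that blow up in finite time are dense in the energy norm. For $SU(2)$ the blow-up is stable, with no symmetry assumed. The potential blows up at the self-similar rate, while the curvature grows at most logarithmically. We also prove that the massless limit is regular: locally in time for finite-energy data, and for smooth data on every bounded time interval, past the singularities, in a class of weak solutions. The mass forces the Lorenz gauge, and the local theory and the curvature bound use the idea of Selberg and Tesfahun of treating the potential and the curvature in this gauge as separate unknowns.
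\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{Intro}

Fix a compact Lie group $G\subset U(N)$, with Lie algebra $\g$ and invariant inner product $\angles{X,Y}=\operatorname{Re}\tr(XY^*)$. For a $\g$-valued potential $A=(A_0,\bA)$ on $\R^{1+3}$, write
$$
  D_\alpha=\partial_\alpha+[A_\alpha,\cdot],
  \qquad
  F_{\alpha\beta}=F[A]_{\alpha\beta}=\partial_\alpha A_\beta-\partial_\beta A_\alpha+[A_\alpha,A_\beta].
$$
The metric has signature $(-,+,+,+)$, greek indices run from $0$ to $3$, latin indices from $1$ to $3$, and repeated indices are summed. The \emph{massive Yang-Mills equations}, or Yang-Mills-Proca equations, with mass $m>0$ are
\begin{equation}\label{MYM}
  D^\alpha F_{\alpha\beta}=m^2A_\beta.
\end{equation}
We identify $F$ with the pair $(E,B)$, where $E_i=F_{0i}$ and $B_i=\frac12\varepsilon_{ijk}F_{jk}$. Smooth solutions conserve the energy
$$
  \mathcal E(t)=\frac12\int_{\R^3}|E|^2+|B|^2+m^2|A_0|^2+m^2|\bA|^2\,dx.
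$$

For abelian $\g$, \eqref{MYM} is Proca's linear equation. For $m=0$ it is the Yang-Mills system, whose smooth solutions are global in temporal gauge by the theorem of Eardley and Moncrief \cite{EM}. This paper answers two questions about the remaining case.
\begin{itemize}
\item Does global regularity survive when $m>0$?
\item Do the solutions converge to Yang-Mills fields as $m\to0$?
\end{itemize}
The second is the classical counterpart of an old problem in field theory. Van Dam and Veltman \cite{vDV} found that the limit is singular in quantum perturbation theory, and Vainshtein and Khriplovich \cite{VK} conjectured that it is regular in the full nonlinear theory. See \cite{Hell} for a recent formal analysis.

\subsection{The Lorenz condition}

Since $D^\beta D^\alpha F_{\alpha\beta}=0$, equation \eqref{MYM} implies
\begin{equation}\label{Lorenz}
  \partial^\alpha A_\alpha=0.
\end{equation}
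The temporal and Coulomb gauges, on which the global theory of \cite{EM,KM} is built, are therefore not available.

Selberg and Tesfahun \cite{ST} showed how to work under \eqref{Lorenz}. They let $A$ and $F$ evolve as separate unknowns, found that \eqref{Lorenz} turns the main nonlinear terms into null forms, and closed the system with $F$ more regular than $\partial A$. Their null form estimates give a local theory which is uniform in $m$. The same separation, applied to size rather than regularity, shows that at our singularities $F$ is far smaller than $\partial A$. For weak solutions, the equation for $F$ can be estimated even after $A$ has lost all regularity.

The source of the singularities is visible when $m=0$ and $F=0$. Then $A=U^{-1}dU$, and \eqref{Lorenz} says that $U$ is a wave map into $G$; in physics $U$ is the Stueckelberg field \cite{KG}. Such maps can blow up, as Shatah \cite{Shatah} proved. For $m=0$ this is only a failure of the gauge. For $m>0$ the potential is observable, but $F$ can no longer vanish, and one has to show that the singularity survives the coupling.

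\subsection{The Cauchy problem}

Put $[\bA\times X]_i=\varepsilon_{ijk}[A_j,X_k]$ and $\curl_AX=\nabla\times X+[\bA\times X]$. Then \eqref{MYM} is equivalent to the first-order system
\begin{equation}\label{First}
\left\{
\begin{aligned}
  \partial_tA_0&=\partial_iA_i,\\
  \partial_t\bA&=\nabla A_0+[\bA,A_0]+E,\\
  D_0E&=-\curl_AB-m^2\bA,\\
  D_0B&=\curl_AE,
\end{aligned}
\right.
\end{equation}
together with the constraints
\begin{equation}\label{Constraints}
  B=\nabla\times\bA+\tfrac12[\bA\times\bA],\qquad D_iE_i=-m^2A_0.
\end{equation}

\begin{definition}
A \emph{data set} is a pair $a=(a_0,\ba)\in H^1(\R^3)$, $f=(e,b)\in L^2(\R^3)$ satisfying \eqref{Constraints}. It is \emph{smooth} if it lies in $H^\infty=\bigcap_kH^k$. A data set with $a_0=0$ is a data set for every $m\ge0$.
\end{definition}

Local existence in Lorenz gauge for regular data is classical \cite{GV}. Small, smooth, localised data give global solutions of \eqref{MYM}, by the theory of quadratic Klein-Gordon systems \cite{Klainerman,Shatah85}. We know of no earlier theorem deciding the problem for general smooth data. Turok and Zadrozny \cite{TZ} observed collapse numerically in the related $SU(2)$ Higgs model. Other self-interacting vector fields break down by losing hyperbolicity \cite{CHWB}, but that cannot happen for the semilinear system \eqref{First}.

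Our first result is a direct application of the estimates of \cite{ST}.

\begin{theorem}\label{LocalThm}
There is $s<1$ with the following property. For $0<m\le1$, every data set launches a solution
$$
  A\in C([-T,T];H^s),\qquad F\in C([-T,T];L^2),
$$
where $T>0$ depends only on $\norm{a}_{H^s}+\norm{f}_{L^2}$. The solution is smooth for smooth data and is a locally Lipschitz function of $(a,f)\in H^s\times L^2$. If $a_0=0$, and $(A^m,F^m)$ is the solution with mass $m$, then
$$
  \sup_{|t|\le T}\left(\norm{A^m(t)-A^0(t)}_{H^s}+\norm{F^m(t)-F^0(t)}_{L^2}\right)\le Cm^2,
$$
where $(A^0,F^0)$ is the Lorenz-gauge Yang-Mills field constructed in \cite{ST}.
\end{theorem}

The energy controls $F$ in this theorem, but not the $H^s$-norm of $A$. Our main result shows that this gap is real.

\begin{definition}
A smooth data set \emph{blows up} at $(T,x_*)$ if it has a smooth solution in the cone $\{|x-x_*|\le T-t,\ 0\le t<T\}$, and for some $C$, with suprema taken over the time slices of the cone,
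$$
  \frac{1}{C(T-t)}\le\sup|A(t)|\le\frac{C}{T-t},
  \qquad
  \sup|F(t)|\le C\left(1+\left|\log(T-t)\right|\right).
$$
\end{definition}

By finite speed of propagation, such data have no smooth solution on $[0,T]\times\R^3$. The energy density is unbounded in the cone.

\begin{theorem}\label{BlowupThm}
Let $\g$ be non-abelian and $m>0$. Let $(\bar a,\bar f)$ be any smooth data set, and let $\varepsilon>0$.
\begin{enumerate}
\item[(a)] There is a smooth data set $(a,f)$, equal to $(\bar a,\bar f)$ for $|x|\ge\varepsilon$, which blows up at a time $T<\varepsilon$ and satisfies
$$
  \norm{a-\bar a}_{L^2}+\norm{f-\bar f}_{L^2}<\varepsilon.
$$
\item[(b)] If $G=SU(2)$, then $(a,f)$ can be chosen so that, for some $k$, all smooth data sets in an $H^k$-neighbourhood of it also blow up before time $\varepsilon$.
\end{enumerate}
\end{theorem}

In particular, there is blow-up from smooth, compactly supported data of arbitrarily small energy. The profile is Shatah's wave map, found in closed form by Turok and Spergel \cite{TS}. The perturbation scheme is a discrete version of the one Donninger \cite{Donninger} used for equivariant wave maps. Part (a) needs no spectral information on the profile. Part (b) uses the mode stability theorem of Weissenbacher, Koch and Donninger \cite{WKD}, which extends the equivariant result of \cite{CDX}; see \cite{DM} for higher dimensions.

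To follow the massless limit beyond the singularities we need weak solutions.

\begin{definition}
A \emph{weak solution} is a pair $(A,F)\in L^\infty(0,\infty;L^2)$ which satisfies \eqref{Constraints} and the last three equations of \eqref{First} as distributions, takes the initial values $(\bA,E,B)(0)=(\ba,e,b)$, and obeys $\mathcal E(t)\le\mathcal E(0)$ for a.e.\ $t$. Here $\mathcal E(0)$ is the energy of the data.
\end{definition}

The equations make $\bA$, $E$ and $B$ weakly continuous in time, so the initial values are defined.

\begin{theorem}\label{WeakThm}
\emph{(a)} If $G=U(N)$ or $SU(N)$ and $m>0$, every data set has a weak solution.

\emph{(b)} For any $G$, let $(\bar A,\bar F)$ be the temporal-gauge Yang-Mills field with smooth data $(\bar\ba,\bar f)$, and let $T>0$. There is a constant $C$ such that every weak solution with mass $0<m\le1$ and data $(a,f)$ satisfies
$$
  \norm{VFV^{-1}-\bar F}_{L^\infty(0,T;L^2)}
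  \le C\left(\norm{\ba-\bar\ba}_{L^2}+\norm{f-\bar f}_{L^2}+m\norm{a}_{L^2}+m\right).
$$
Here $V$ is the $G$-valued solution of $\partial_tV=VA_0$, $V(0)=I$.
\end{theorem}

For fixed smooth data with $a_0=0$, the curvature thus converges modulo gauge at the rate $O(m)$ on every bounded time interval. Part (a) adapts the penalisation method of \cite{Shatah}, and part (b) is a relative energy argument of the kind used in \cite{Struwe}.

\begin{remark}
We do not claim that weak solutions are unique. For limit data that merely have finite energy, we prove convergence only on the interval of Theorem \ref{LocalThm}. Nothing is asserted about the quantum theory.
\end{remark}

Section \ref{Eqs} records the equations for $A$ and $F$, and section \ref{LWP} proves Theorem \ref{LocalThm}. The two parts of Theorem \ref{BlowupThm} occupy sections \ref{Blowup} and \ref{Stable}. Weak solutions are treated in section \ref{Weak}.

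\section{The equations for $A$ and $F$}\label{Eqs}

\subsection{First-order system}

The equations \eqref{First} are, in order, the Lorenz condition, the definition of $E$, the spatial part of \eqref{MYM} and the Bianchi identity. We regard them as a system for the independent unknowns $u=(A,F)$. It is semilinear and symmetric hyperbolic, with speeds $0$ and $\pm1$. Hence smooth solutions exist locally, are unique in domains of dependence, and continue as long as they stay bounded in $H^2$.

The constraints propagate. Let $B[A]$ be the right side of the first equation in \eqref{Constraints}. The Bianchi identity for $A$ gives $D_0(B-B[A])=0$. Once $B=B[A]$, we also have
$$
  D_0(D_iE_i+m^2A_0)=[E_i,E_i]-[B_i,B_i]+m^2(\partial_tA_0-\partial_iA_i)=0.
$$

\subsection{Wave equations and null structure}

Let $(A,F)$ be a smooth solution of \eqref{MYM}. Applying $D^\alpha$ to the Bianchi identity gives
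$$
  D^\alpha D_\alpha F_{\beta\gamma}+2[F^\alpha{}_\beta,F_{\gamma\alpha}]
  =m^2(D_\beta A_\gamma-D_\gamma A_\beta)
  =m^2\left(F_{\beta\gamma}+[A_\beta,A_\gamma]\right).
$$
By \eqref{Lorenz} and \cite[Lemma 1]{ST}, the expression $[A^\alpha,\partial_\alpha\phi]$ is a sum of null forms $Q_{\alpha\beta}(|\nabla|^{-1}RA,\phi)$, where $R$ denotes Riesz transforms. In \cite[Section 3]{ST} the left side above, and that of \eqref{MYM}, are rewritten in terms of null forms, using only \eqref{Lorenz} and $F=F[A]$. Therefore
\begin{equation}\label{Waves}
\left\{
\begin{aligned}
  \square A_\beta&=\mathfrak M_\beta+m^2A_\beta,\\
  \square F_{\beta\gamma}&=\mathfrak N_{\beta\gamma}+m^2\left(F_{\beta\gamma}+[A_\beta,A_\gamma]\right),
\end{aligned}
\right.
\end{equation}
where $\square=\partial^\alpha\partial_\alpha$, and $\mathfrak M$, $\mathfrak N$ are the nonlinearities of \cite[Section 4]{ST}.

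\section{Local well-posedness}\label{LWP}

Let $X_\pm^{s,\theta}$ be the space with norm $\Vert\angles{\xi}^s\angles{-\tau\pm\angles{\xi}}^\theta\widetilde\phi(\tau,\xi)\Vert_{L^2}$, restricted to $|t|<T<1$. Put $\phi_\pm=\frac12(\phi\pm(i\angles{\nabla})^{-1}\partial_t\phi)$. We need the following result.

\begin{lemma}[{\cite[Lemma 4 and Section 5]{ST}}]\label{STLemma}
There are $3/4<s<1$ and $1/2<\theta<\theta'<1$ such that $\mathfrak M$ and $\mathfrak N$ are finite sums of bounded, translation invariant multilinear maps of $(A_\pm,F_\pm)\in X_\pm^{s,\theta}\times X_\pm^{0,\theta}$ into $X_\pm^{s-1,\theta'-1}$ and $X_\pm^{-1,\theta'-1}$, respectively.
\end{lemma}

The mass terms in \eqref{Waves} have the same property, because $\theta'<1$ and $H^s\subset L^4$. The linear estimate gains a factor $T^{\theta'-\theta}$ \cite[Lemma 3]{ST}. So the iteration of \cite[Theorem 2]{ST} solves \eqref{Waves} on an interval that depends only on the norm of $(A,\partial_tA,F,\partial_tF)(0)$ in $H^s\times H^{s-1}\times L^2\times H^{-1}$, uniformly for $0\le m\le1$. The solution is unique in these spaces and is Lipschitz in the data and in $m^2$. Higher regularity persists on the same interval.

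We read off the initial time derivatives from \eqref{First}. They are locally Lipschitz functions of $(a,f,m^2)\in H^s\times L^2\times[0,1]$, since $L^3\cdot L^2\subset H^{-1}$. For a smooth data set, the smooth solution of \eqref{First} solves \eqref{Waves}, so it agrees with the solution just constructed. Its higher norms then stay bounded, and it exists on all of $[-T,T]$.

Theorem \ref{LocalThm} now follows by passing to the limit, using the next lemma.

\begin{lemma}\label{Density}
For $m>0$, every data set is a limit in $H^1\times L^2$ of smooth data sets.
\end{lemma}

\begin{proof}
Take $\ba^n\to\ba$ and $\tilde a_0^n\to a_0$ in $H^1$, and $\tilde e^n\to e$ in $L^2$, all in $H^\infty$. Let $D^n$ be the covariant derivative of $\ba^n$. Then $r_n=D_i^n\tilde e_i^n+m^2\tilde a_0^n\to0$ in $H^{-1}$. Kato's inequality gives $\norm{\chi}_{L^6}\lesssim\norm{D^n\chi}_{L^2}$, so the operators $1-D_i^nD_i^n$ are uniformly coercive on $H^1$. The solutions $\chi_n\in H^\infty$ of $(1-D_i^nD_i^n)\chi_n=r_n$ therefore tend to zero in $H^1$. Set $e^n=\tilde e^n+D^n\chi_n$, $a_0^n=\tilde a_0^n-m^{-2}\chi_n$ and $b^n=B[\ba^n]$.
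\end{proof}

\section{Blow-up}\label{Blowup}

We now place the data at $t=-1$ and work in the cone $K=\{|x|\le-t,\ -1\le t<0\}$. Let $\Omega$ be the unit ball and $\mu=m^2$. If $u=(A,F)$ solves \eqref{First} with parameter $\mu$, then
\begin{equation}\label{Scaling}
  u_\sigma(t,x)=(\sigma A,\sigma^2F)(\sigma t,\sigma x)
\end{equation}
solves it with parameter $\sigma^2\mu$.

Identify $SU(2)$ with the unit quaternions and $\R^3$ with the imaginary ones. Since $\g$ is non-abelian, there is a homomorphism $\iota\colon SU(2)\to G$ with injective differential. For $t<0$ define
$$
  \Psi(t,x)=\iota\exp\left(\psi\,\frac{x}{|x|}\right),\qquad \psi=2\arctan\frac{|x|}{|t|}.
$$
This map is smooth. It is a wave map, because $-\psi_{tt}+\psi_{rr}+2\psi_r/r=\sin(2\psi)/r^2$ with $r=|x|$. Thus $\mathring A=\Psi^{-1}d\Psi$ is flat and satisfies \eqref{Lorenz}, and $\mathring u=(\mathring A,0)$ is a scale invariant solution of \eqref{First} with $\mu=0$. Note that $|\mathring A(t,0)|=c/|t|$ with $c>0$, and that the covariant derivative of $\mathring A$ obeys
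\begin{equation}\label{Conj}
  \Psi(\mathring D_\alpha X)\Psi^{-1}=\partial_\alpha(\Psi X\Psi^{-1}).
\end{equation}

\subsection{The renormalisation map}

For $k\ge3$, let $\mathcal X_k=H^k(\Omega)\times\R$. Its elements $v=(a,f,\mu)$ represent the data $\mathring u(-1)+(a,f)$ and the parameter $\mu$. No constraints are imposed.

For small $v$, the solution $u$ of \eqref{First} exists in $K$ up to $t=-1/2$. It depends smoothly on $v$ in the $H^k$-norm on time slices, and it is smooth if $v$ is. To see this, write the system for $u-\mathring u$, cut off its coefficients outside $K$, extend the data to $\R^3$, and apply the implicit function theorem in $C([-1,-1/2];H^k)$. The restriction to $K$ does not depend on the extensions. Define
$$
  \mathcal R(v)=\left(u_{1/2}(-1)-\mathring u(-1),\ \mu/4\right),\qquad L=\mathcal R'(0).
$$
Then $\mathcal R$ is a smooth map near $0\in\mathcal X_k$, with $\mathcal R(0)=0$.

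\begin{lemma}\label{Quasicompact}
For all large $k$, $L$ is the sum of an operator of finite rank and an operator of norm at most $1/8$ on $\mathcal X_k$.
\end{lemma}

\begin{proof}
Use the norms $\norm{v}_k^2=\Vert\nabla^k(a,f)\Vert_{L^2(\Omega)}^2+\norm{v}_{k-1}^2$, with $|\mu|$ included in $\norm{v}_0$. The linearised system has constant principal coefficients and smooth coefficients of order zero. For its solution $w$, the energy estimate in $K$ gives
$$
  \Vert\nabla^kw(-1/2)\Vert_{L^2(|x|<1/2)}\le C_0\norm{v}_k+C_k\norm{v}_{k-1}.
$$
Here $C_0$ depends only on the supremum of the coefficients, and not on $k$. The rescaling \eqref{Scaling} multiplies the left side by at most $2^{1/2-k}$. As $L$ is also bounded on $\mathcal X_{k-1}$, we get for large $k$
$$
  \norm{Lv}_k\le\tfrac1{16}\norm{v}_k+C_k'\norm{v}_{k-1}.
$$
By Rellich's theorem, the last term is at most $\frac1{16}\norm{v}_k$ on a closed subspace of finite codimension. Compose $L$ with the orthogonal projections onto this subspace and its complement.
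\end{proof}

Fix such a $k$. The spectrum of $L$ in $|z|\ge1/4$ consists of finitely many eigenvalues of finite multiplicity. Let $P$ be the spectral projection for $|z|\ge1$, and $Y$ its range. There are $\vartheta<1$ and $p\ge0$ such that
\begin{equation}\label{Dichotomy}
  \norm{L^n(1-P)}\le C\vartheta^n,\qquad \norm{L^{-n}P}\le C(1+n)^p\qquad(n\ge0).
\end{equation}

\subsection{The non-decaying directions}

When $\mu=0$, the linearised equations for $F$ do not involve the perturbation of $A$. Let $L_F$ be the corresponding block of $L$. By \eqref{Conj}, $\Psi F\Psi^{-1}$ solves the flat system $\partial_tE=-\nabla\times B$, $\partial_tB=\nabla\times E$, which conserves the $H^k(\R^3)$-norm of extended data. For $j\ge2$, the dilations $g\mapsto g(\sigma\cdot)$ with $\sigma\le1$ are uniformly bounded from $H^j(\R^3)$ to $H^j(\Omega)$, by Sobolev embedding. Since $\Psi$ is homogeneous of degree zero, the factor $\sigma^2$ in \eqref{Scaling} gives
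\begin{equation}\label{LF}
  \norm{L_F^n}\le C4^{-n}.
\end{equation}
So the curvature contracts under renormalisation, whatever the potential does at the linear level.

\begin{lemma}\label{YLemma}
Every $v\in Y$ is smooth on $\overline\Omega$ and has the form $((\eta,\mathring D_i\xi),0,0)$ with $\g$-valued functions $\eta$ and $\xi$.
\end{lemma}

\begin{proof}
Write $v=L^nv_n$, with $v_n\in Y$ and $\norm{v_n}_k\lesssim(1+n)^p$. The $\mu$-component of $v$ is then $O(4^{-n}(1+n)^p)$ for all $n$, so it vanishes on $Y$. By \eqref{LF}, so does the $f$-component.

The linearisation of the second equation in \eqref{First} is now $\mathring D_0a_i=\mathring D_ia_0$. By \eqref{Conj}, $\omega=\nabla\times(\Psi\ba\Psi^{-1})$ is independent of $t$. Hence $L^n$ acts on it by $\omega\mapsto4^{-n}\omega(2^{-n}\cdot)$, with norm $O(4^{-n})$ on $H^{k-1}(\Omega)$. As before, $\omega=0$ on $Y$. So $\Psi\ba\Psi^{-1}$ is a gradient, which means that $a_i=\mathring D_i\xi$.

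For smoothness, let $k'>k$, and let $Y'$, $P'$ be defined as above on $\mathcal X_{k'}$. Then $Y'\subset Y$, and $P(1-P')=0$ by \eqref{Dichotomy}. Thus $P\mathcal X_{k'}=Y'$. This space is dense in the finite-dimensional space $Y$, so $Y=Y'\subset\mathcal X_{k'}$.
\end{proof}

\subsection{Convergent orbits}

\begin{lemma}\label{Shooting}
Let $Z$ be a finite-dimensional space. Let $\Gamma_0\colon Z\to\mathcal X_k$ be $C^1$ near $0$, with $\Gamma_0(0)=0$ and $P\Gamma_0'(0)Z=Y$. For each small $r>0$ there is $\delta>0$ with the following property. If $\Gamma$ is continuous on $\{|z|\le r\}$ and $\sup\norm{\Gamma-\Gamma_0}_k\le\delta$ there, then for some $|z|\le r$,
$$
  \norm{\mathcal R^n\Gamma(z)}_k\le Cr\vartheta^n\qquad(n\ge0).
$$
\end{lemma}

\begin{proof}
We use the Lyapunov-Perron method. Write $\mathcal R=L+\mathcal N$, so that $\mathcal N(0)=0$ and $\mathcal N'(v)=O(\norm{v}_k)$. For small $w\in\ker P$, consider
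$$
  v_n=L^nw+\sum_{0\le j<n}L^{n-1-j}(1-P)\mathcal N(v_j)-\sum_{j\ge n}L^{n-1-j}P\mathcal N(v_j).
$$
By \eqref{Dichotomy}, the right side is a contraction on a small ball for the norm $\sup_n\vartheta^{-n}\norm{v_n}_k$. Its fixed point satisfies $v_{n+1}=\mathcal R(v_n)$ and $\norm{v_n}_k\lesssim\vartheta^n\norm{w}_k$. Moreover $v_0=w+h(w)$, where $h$ is continuous, takes values in $Y$, and is $O(\norm{w}_k^2)$.

Pass to a subspace of $Z$ on which $M=P\Gamma_0'(0)$ is bijective onto $Y$. The continuous map
$$
  z\mapsto z-M^{-1}\left(P\Gamma(z)-h((1-P)\Gamma(z))\right)
$$
is $o(r)+O(\delta)$ on $\{|z|\le r\}$. By Brouwer's theorem it has a fixed point, and at that point $\Gamma(z)$ has the form $w+h(w)$.
\end{proof}

\begin{lemma}\label{Asymptotics}
Let $v_0$ be smooth, and let $v_n=\mathcal R^nv_0$ satisfy $\norm{v_n}_k\le c_0\vartheta^n$ with $c_0$ small. Then the solution is smooth in $K$, and with $2^{-\gamma}=\vartheta$,
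$$
  |A-\mathring A|\lesssim c_0|t|^{\gamma-1},\qquad |F|\lesssim1+\left|\log|t|\right|.
$$
\end{lemma}

\begin{proof}
The part of $K$ with $2^{-n-1}\le|t|\le2^{-n}$ is covered by rescaling the solution with data $v_n=(a_n,f_n,4^{-n}\mu)$. This gives existence, smoothness and the bound on $A$.

The last two equations of \eqref{First} are linear in $F$, with source $\mu\bA$. So the $f$-component of $\mathcal R$ vanishes when $f=0$ and $\mu=0$, and by Taylor's formula
$$
  f_{n+1}=L_Ff_n+O\left(4^{-n}+\vartheta^n\norm{f_n}_{H^k}\right).
$$
Put $q_n=4^n\norm{f_n}_{H^k}$. By \eqref{LF}, $q_n\lesssim1+n+\sum_{j<n}\vartheta^jq_j$, and Gronwall's inequality gives $q_n\lesssim1+n$. The same linearity bounds the rescaled curvature by $C(1+n)4^{-n}$ throughout the $n$-th step. Undoing the scaling, we get $|F|\lesssim1+n$.
\end{proof}

\subsection{Proof of Theorem \ref{BlowupThm}(a)}\label{Gluing}

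By Lemma \ref{YLemma}, there is a finite-dimensional space $Z$ of pairs $z=(\eta,\xi)\in C_c^\infty(2\Omega)$ such that the elements $((\eta,\mathring D_i\xi),0,0)$, restricted to $\Omega$, span $Y$.

For small $\rho>0$, let $\bar a^\rho=\rho\,\bar a(\rho\cdot)$ and $\bar f^\rho=\rho^2\bar f(\rho\cdot)$. This is a data set for $\mu=m^2\rho^2$. Fix $\chi\in C_c^\infty(3\Omega)$ with $\chi=1$ on $2\Omega$. With $\psi$ and $\mathring A$ evaluated at $t=-1$, set
$$
  V=\iota\exp\left(\chi\psi\frac{x}{|x|}\right)\exp\xi,
  \qquad
  g_1=-\chi\int_0^{x_1}V(\mathring A_0+\eta)V^{-1}\,dx_1',
  \qquad g_2=g_3=0.
$$
Define new data by
\begin{align*}
  a_0&=V^{-1}\left(\bar a_0^\rho-\partial_ig_i-[\bar a_i^\rho,g_i]\right)V,
  &\ba&=V^{-1}\bar\ba^\rho V+V^{-1}\nabla V,\\
  e&=V^{-1}(\bar e^\rho+\mu g)V,
  &b&=V^{-1}\bar b^\rho V.
\end{align*}
By gauge covariance they satisfy \eqref{Constraints}, and they equal $(\bar a^\rho,\bar f^\rho)$ outside $3\Omega$. As $\rho\to0$, uniformly for bounded $z$, we have
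\begin{equation}\label{Limit}
  (a_0,\ba,f,\mu)\to(\mathring A_0+\eta,\ V^{-1}\nabla V,\ 0,\ 0)\qquad\text{in }C^\infty(\overline{2\Omega}).
\end{equation}
Restricting to $\Omega$ and subtracting $\mathring u(-1)$, we obtain continuous maps $\Gamma_\rho\to\Gamma_0$ into $\mathcal X_k$. The limit satisfies $\Gamma_0(0)=0$ and $\Gamma_0'(0)z=((\eta,\mathring D_i\xi),0,0)$.

By Lemmas \ref{Shooting} and \ref{Asymptotics}, for every small $\rho$ there is $z$ such that these data blow up at the vertex of $K$. The constraints propagate in $K$, so the solution solves \eqref{MYM}.

Now undo the scaling by $\rho$ and translate the initial time to $0$. The resulting data set has mass $m$ and blows up at time $\rho$. It differs from $(\bar a,\bar f)$ only for $|x|<3\rho$, where $|a|\lesssim1/\rho$ and $|f|\lesssim1$. The $L^2$-distance is therefore $O(\rho^{1/2})$. \qed

\section{Stability of the blow-up}\label{Stable}

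In this section $G=SU(2)=S^3$. Use the coordinates $\tau=-\log|t|$ and $y=x/|t|$, in which $\Psi$ depends only on $y$ and is the inverse stereographic projection. A \emph{Jacobi field} is a solution of the wave map equation linearised at $\Psi$. We need the following mode stability result.

\begin{theorem}[\cite{WKD}]\label{ModeThm}
Let $e^{\lambda\tau}\phi(y)$ be a nonzero complex Jacobi field, with $\operatorname{Re}\lambda\ge0$ and $\phi$ smooth on $\overline\Omega$. Then either $\lambda=1$ and the field is generated by space-time translations, or $\lambda=0$ and it is generated by Lorentz transformations and rotations of $S^3$.
\end{theorem}

\subsection{Absence of Jordan blocks}

\begin{lemma}\label{Jordan}
There is no Jacobi field $e^{\lambda\tau}(\tau\phi+\phi_1)$ with $\operatorname{Re}\lambda\ge0$, with $\phi$, $\phi_1$ smooth on $\overline\Omega$, and with $\phi\ne0$.
\end{lemma}

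\begin{proof}
Let $\bar\nabla$ be the pull-back connection. The Jacobi equation is $\bar\nabla^\alpha\bar\nabla_\alpha\zeta+t^{-2}\mathcal K(y)\zeta=0$, where the curvature term $\mathcal K$ is symmetric. For the field in question it becomes
\begin{equation}\label{Chain}
  J(\lambda)\phi=0,\qquad J(\lambda)\phi_1=(2\lambda+1+2y\cdot\bar\nabla)\phi,
\end{equation}
where
$$
  J(\lambda)=\bar\nabla_i\bar\nabla_i-(\lambda+1+y\cdot\bar\nabla)(\lambda+y\cdot\bar\nabla)+\mathcal K.
$$
By Theorem \ref{ModeThm}, $\lambda\in\{0,1\}$, and we may take $\phi$ and $\phi_1$ real.

\emph{The case $\lambda=1$.} We have $J(1)=\bar\nabla_i(\delta_{ij}-y_iy_j)\bar\nabla_j-2+\mathcal K$. This operator is symmetric on $\Omega$, with no boundary terms. Pairing the second equation in \eqref{Chain} with $\phi$ gives
$$
  0=\int_\Omega\operatorname{div}\left(y|\phi|^2\right)dy=\int_{S^2}|\phi|^2.
$$
Now $\phi=c^\alpha\partial_\alpha\Psi$ at $t=-1$ for a constant vector $c$, and the kernel of $d\Psi$ at $(-1,y)$ is spanned by $(-1,y)$. So $c$ is parallel to $(-1,y)$ for every $y\in S^2$. Hence $c=0$, a contradiction.

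\emph{The case $\lambda=0$.} Write $y=r\omega$ with $\omega\in S^2$. At $r=1$ the radial derivatives in $J(0)$ cancel, and what remains is the symmetric operator $\bar\Delta_{S^2}+\mathcal K$ on the sphere. By \eqref{Chain}, $\phi+2\bar\nabla_r\phi$ is therefore orthogonal in $L^2(S^2)$ to the restriction of every smooth solution $\phi'$ of $J(0)\phi'=0$.

These solutions are the fields $d\Psi(X)$ with
$$
  X=\nu\times y+\left(\tfrac12(1-r^2)p+(p\cdot y)y\right)+\left(q-(q\cdot y)y\right),\qquad\nu,p,q\in\R^3.
$$
The first two terms are the Killing fields of $S^3$, and the third comes from the boosts. Write $p_r=p\cdot\omega$ and $p_\perp=p-p_r\omega$, and likewise for $q$. At $r=1$,
$$
  X=\nu\times\omega+p_r\omega+q_\perp,\qquad
  \partial_rX=\nu\times\omega+(p_r-2q_r)\omega-p_\perp.
$$
In the orthonormal frame that is parallel along rays, $d\Psi(X)$ has components $2X/(1+r^2)$. So at $r=1$, $\phi$ has components $X$, and $\phi+2\bar\nabla_r\phi$ has components
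$$
  2\partial_rX-X=\nu\times\omega+(p-4q)_r\,\omega-(2p+q)_\perp.
$$
The families $\nu'\times\omega$, $p_r'\omega$ and $q_\perp'$ are mutually orthogonal in $L^2(S^2)$. Orthogonality to all three forces $\nu=0$, $p=4q$ and $2p+q=0$. Hence $\phi=0$, again a contradiction.
\end{proof}

\begin{lemma}\label{Symmetries}
Every element of $Y$ is the variation of $\mathring u(-1)$ under an infinitesimal combination of translations, boosts and conjugations by constants in $G$.
\end{lemma}

\begin{proof}
Let $a$ be a linearised solution with data in $Y$. By Lemma \ref{YLemma} and its proof, $a$ is smooth in $K$ and $\Psi a\Psi^{-1}$ is a closed one-form. So $a=\mathring D\xi$, and the linearised Lorenz condition says that $\zeta=\Psi\xi$ is a Jacobi field. It is determined up to the addition of $c\Psi$ with $c\in\g$ constant. Let $\mathcal J$ be the finite-dimensional space of all fields $\zeta$ obtained in this way.

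The rescaled linear solution maps from $t=-1$ to $t=-\sigma$ commute with $L$, so they preserve $Y$. Hence $\mathcal J$ is invariant under forward translation in $\tau$, and the eigenvalues of $\partial_\tau$ on $\mathcal J$ have nonnegative real part. By Lemma \ref{Jordan}, $\partial_\tau$ is diagonalisable on $\mathcal J$. By Theorem \ref{ModeThm}, $\mathcal J$ is therefore generated by symmetries.

Spatial rotations act on $\Psi$ as rotations of $S^3$ do. The latter are the left and right multiplications, which respectively fix and conjugate $\mathring A$.
\end{proof}

\subsection{Proof of Theorem \ref{BlowupThm}(b)}

Consider smooth data that satisfy \eqref{Constraints}, with
\begin{equation}\label{Close}
  \norm{u(-1)-\mathring u(-1)}_{H^{k+2}(2\Omega)}+\mu<\delta'.
\end{equation}
If $\delta'$ is small, the solution exists on the set $\{|t+1|\le1/4,\ |x|\le3/2\}$. It solves \eqref{MYM} there and is within $O(\delta')$ of $\mathring u$ in $C^k$.

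Let $z\in\R^{10}$ parametrise small translations, boosts and constant conjugations. All of these are symmetries of \eqref{MYM}. Apply the transformation $z$ to $u$, restrict to $\{-1\}\times\Omega$, and subtract $\mathring u(-1)$. Together with $\mu$, this defines a continuous map $\Gamma(z)\in\mathcal X_k$.

Let $\Gamma_0$ be the map obtained in the same way from $\mathring u$, with $\mu=0$. Then $\norm{\Gamma-\Gamma_0}_k\lesssim\delta'$, and $P\Gamma_0'(0)$ is onto $Y$ by Lemma \ref{Symmetries}. For small $\delta'$, Lemmas \ref{Shooting} and \ref{Asymptotics} show that one of the transformed solutions blows up at the vertex of $K$. Transforming back, we find that $u$ blows up at a point near the origin. The rates are the same, since $|t|$ changes by a bounded factor in the cone under a small boost.

By \eqref{Limit}, the data of section \ref{Gluing} with $z=0$ satisfy the open condition \eqref{Close} when $\rho$ is small. Undoing the scaling proves (b), with $k+2$ in place of $k$. \qed

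\section{Weak solutions and the massless limit}\label{Weak}

For test fields $\varphi\in C_c^\infty([0,\infty)\times\R^3)$, the equations for $F$ with their initial conditions read
\begin{equation}\label{WeakForm}
\left\{
\begin{aligned}
  \iint\angles{E,D_0\varphi}-\angles{B,\curl_A\varphi}-m^2\angles{\bA,\varphi}&=-\int\angles{e,\varphi(0)},\\
  \iint\angles{B,D_0\varphi}+\angles{E,\curl_A\varphi}&=-\int\angles{b,\varphi(0)}.
\end{aligned}
\right.
\end{equation}
By bounded approximation, they remain valid for $\varphi\in H^1_{t,x}\cap L^\infty$ with bounded time support.

\subsection{Proof of Theorem \ref{WeakThm}(a)}

Let $G=U(N)$, and approximate the data by smooth data sets $(a^n,f^n)$ as in Lemma \ref{Density}. Consider the Yang-Mills-Higgs system for a connection $W$ and an $N\times N$ matrix field $\Phi$, with $\mathcal D_\alpha\Phi=\partial_\alpha\Phi+W_\alpha\Phi$ and energy
$$
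  \frac12\int|F[W]|^2+m^2|\mathcal D\Phi|^2+n|\Phi^*\Phi-I|^2\,dx.
$$
Its Yang-Mills equation is
\begin{equation}\label{YMH}
  \partial^\alpha F[W]_{\alpha\beta}+[W^\alpha,F[W]_{\alpha\beta}]=m^2\,\Pi\left((\mathcal D_\beta\Phi)\Phi^*\right),
\end{equation}
where $\Pi$ takes the skew-Hermitian part. In temporal gauge, prescribe $W_i=a_i^n$, $\partial_tW_i=e_i^n$, $\Phi=I$ and $\partial_t\Phi=a_0^n$. These data satisfy the Gauss law, and their energy is that of $(a^n,f^n)$.

Eardley and Moncrief \cite{EM} proved that smooth data have global smooth solutions for any nonnegative invariant Higgs potential of degree at most four. Let $(W^n,\Phi^n)$ be these solutions. By the energy bound and Kato's inequality, $\Phi^n$ is bounded in $L^\infty_tL^6_{x,\mathrm{loc}}$.

On a ball $\mathcal B\subset\R^4$ of radius $r$, we have $\norm{F[W^n]}_{L^2(\mathcal B)}^2\lesssim r$. Uhlenbeck's theorem \cite{Uhlenbeck} states that a connection on a four-dimensional ball whose curvature is small in $L^2$ has a gauge in which its $H^1$-norm is bounded by a constant. For small $r$ we may thus assume that $W^n$ is bounded in $H^1(\mathcal B)\subset L^4(\mathcal B)$. Then $\Phi^n$ is bounded in $H^1(\mathcal B)$ as well.

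Along a subsequence, $W^n\to W$ and $\Phi^n\to U$ weakly in $H^1$, with $W^n\to W$ strongly in $L^2$ and $\Phi^n\to U$ strongly in $L^4$. The limit $U$ is unitary. The gauge invariant fields $(\Phi^n)^*\mathcal D\Phi^n$ and $(\Phi^n)^*F[W^n]\Phi^n$ converge as distributions to
$$
  A=U^*\mathcal DU,\qquad F=U^*F[W]U.
$$
A diagonal argument over a countable cover by such balls defines $(A,F)$ globally. The energy inequality follows from weak lower semicontinuity and a partition of unity.

To identify the curvature, we use the identity
\begin{multline}\label{Identity}
  \partial_\alpha(\Phi^*\mathcal D_\beta\Phi)-\partial_\beta(\Phi^*\mathcal D_\alpha\Phi)\\
  =\Phi^*F[W]_{\alpha\beta}\Phi+(\mathcal D_\alpha\Phi)^*\mathcal D_\beta\Phi-(\mathcal D_\beta\Phi)^*\mathcal D_\alpha\Phi.
\end{multline}
By mollification it holds for $W\in H^1$ and $\Phi\in H^1\cap L^\infty$. For $\Phi=U$ it gives $F=F[A]$. For $\Phi=\Phi^n$ its right side is bounded in $L^\infty_tL^1_{x,\mathrm{loc}}$. So $(\Phi^n)^*\mathcal D_i\Phi^n$ is uniformly Lipschitz in $t$ with values in distributions, and $\bA(0)=\ba$.

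Finally, test \eqref{YMH} and the Bianchi identity on $\mathcal B\cap\{t>0\}$ against a fixed field in $C_c^\infty(\mathcal B)$. Every interior term is a product of a weakly and a strongly convergent factor. In the local gauge, the initial curvature is $\Phi^n(0)f^n\Phi^n(0)^*$, where $\Phi^n(0)$ is unitary and converges in $L^2$ to the trace of $U$. So we may pass to the limit, and the current becomes $m^2UA_\beta U^*$.

The limit identities extend to compactly supported test fields in $H^1\cap L^\infty$. Testing with $U\varphi U^*$, whose $W$-covariant derivative is $U(D\varphi)U^*$, we obtain \eqref{WeakForm} and the Gauss law. Thus $(A,F)$ is a weak solution.

If the data take values in $\mathfrak{su}(N)$, then $\tr A$ solves the linear Proca equation with zero data, so it vanishes. \qed

\subsection{Proof of Theorem \ref{WeakThm}(b)}

For a.e.\ $x$, solve the ordinary differential equation for $V$. Set
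$$
  F'=(E',B')=VFV^{-1},\qquad W_0=0,\qquad W_i=a_i+\int_0^tE_i'\,dt'.
$$
We first show that
\begin{equation}\label{dV}
  \partial_\alpha V=VA_\alpha-W_\alpha V.
\end{equation}
Let $A^\epsilon$ be a mollification of $A$ in $x$. Let $V_\epsilon$ solve $\partial_tV_\epsilon=V_\epsilon A_0^\epsilon$ with $V_\epsilon(0)=I$. By unitarity, $|V_\epsilon-V|\lesssim\int_0^t|A_0^\epsilon-A_0|\,dt'$, so $V_\epsilon\to V$. The connection $W^\epsilon=V_\epsilon A^\epsilon V_\epsilon^{-1}-(dV_\epsilon)V_\epsilon^{-1}$ is temporal, whence $\partial_tW_i^\epsilon=V_\epsilon F[A^\epsilon]_{0i}V_\epsilon^{-1}$. Moreover,
$$
  F[A^\epsilon]_{0i}=E_i^\epsilon+[A_i,A_0]^\epsilon-[A_i^\epsilon,A_0^\epsilon]\to E_i\qquad\text{in }L^1_{\mathrm{loc}}.
$$
So $W^\epsilon\to W$ in $L^1_{\mathrm{loc}}$, and \eqref{dV} follows.

By \eqref{dV}, the fields $V^{-1}\bar EV$ and $V^{-1}\bar BV$, multiplied by a time cutoff, are admissible in \eqref{WeakForm}. Put $w_i=W_i-\bar A_i$. The equations for $\bar F$ give
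$$
  \partial_t\bar E+\curl_W\bar B=[w\times\bar B],\qquad
  \partial_t\bar B-\curl_W\bar E=-[w\times\bar E].
$$
Adding the two identities in \eqref{WeakForm}, we find for a.e.\ $t$
\begin{multline*}
  \int\angles{F',\bar F}(t)-\int\angles{f,\bar f}\\
  =\int_0^t\!\!\int\angles{E',[w\times\bar B]}-\angles{B',[w\times\bar E]}-m^2\angles{V\bA V^{-1},\bar E}.
\end{multline*}
Since $\angles{\bar E,[w\times\bar B]}=\angles{\bar B,[w\times\bar E]}$, we may replace $E'$ and $B'$ on the right by $E'-\bar E$ and $B'-\bar B$.

Now let $\mathcal H=\frac12\norm{F'-\bar F}_{L^2}^2+\frac12m^2\norm{A}_{L^2}^2$, with $\mathcal H(0)$ computed from the data. The field $\bar F$ is bounded on $[0,T]\times\R^3$ by \cite{EM}, and its $L^2$-norm is conserved. The energy inequality therefore gives
$$
  \mathcal H(t)\le\mathcal H(0)+C\int_0^t\left(\mathcal H+\norm{w}_{L^2}^2+m^2\right)dt'.
$$
Since $\partial_tw=E'-\bar E$, we also have
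$$
  \norm{w(t)}_{L^2}^2\le2\norm{\ba-\bar\ba}_{L^2}^2+4T\int_0^t\mathcal H\,dt'.
$$
Gronwall's inequality completes the proof. \qed

\end{document}
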